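\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CC}{{\cal C}}
\newcommand{\FF}{{\cal F}}
\newcommand{\GG}{{\cal G}}
\newcommand{\HH}{{\cal H}}
\newcommand{\NN}{{\cal N}}
\newcommand{\OO}{{\cal O}}
\newcommand{\RR}{{\cal R}}
\newcommand{\Sol}{{\cal S}}
\newcommand{\VV}{{\cal V}}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}
\newcommand{\diam}{\mathop{\rm diam}\nolimits}
\newcommand{\dist}{\mathop{\rm dist}\nolimits}

\theoremstyle{plain}
\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

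\begin{document}
\title{Global exact controllability to a non-stationary solution for a damped non-linear wave equation by three scalar controls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the damped cubic wave equation in a bounded domain of~$\R^3$, driven by a linear combination of three fixed functions of the space variable. These functions are supported in an arbitrarily thin neighbourhood of the boundary and depend only on the geometry. We prove that, by choosing the three time-dependent coefficients, one can steer any smooth solution exactly onto any other one, in a time independent of the two solutions. For the linear wave equation, no finite number of scalar controls can do this. The proof uses non-resonant forced oscillations, whose cubic interaction reproduces a distributed control at a polynomial cost.
\end{abstract}

\tableofcontents

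\setcounter{section}{-1}

\section{Introduction}
\label{s0}
Let $\Omega\subset\R^3$ be a bounded domain with a $C^\infty$ boundary. We deal with the controlled non-linear wave equation (NLW)
\begin{gather}
\p_t^2u+\gamma\p_tu-\Delta u+f(u)=h(t,x)+\eta(t,x),\quad x\in\Omega,\label{0.1}\\
u\bigr|_{\p\Omega}=0.\label{0.2}
\end{gather}
Here $\gamma\in\R$, $f$ is a real polynomial of degree three with a positive leading coefficient, $h\in C^\infty(\R_+\times\overline\Omega)$, and~$\eta$ is a control. By a {\it smooth free solution\/} we mean a solution with $\eta=0$ which is infinitely differentiable up to the boundary.

Ammari, Duyckaerts, and Shirikyan~\cite{ADS} proved that, for $\gamma>0$, a regular non-stationary solution~$\hat u$ can be stabilised by a finite-dimensional feedback acting near the boundary. In their theorem, the initial state has to be close to that of~$\hat u$, the dimension of the control depends on the size of~$\hat u$, and the target is attained only as $t\to\infty$. The last restriction is inherent in the linear theory: finitely many scalar controls cannot bring all smooth solutions of the 3D linear wave equation to rest (see Remark~\ref{r4.4}). We shall show that, for smooth states, the non-linear term makes it possible to remove all three restrictions. The control will have the form
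\begin{equation}\label{0.3}
\eta(t,x)=\zeta_0(t)\phi_0(x)+\zeta_1(t)\phi_1(x)+\zeta_2(t)\phi_2(x),
\end{equation}
where the functions~$\phi_i$, called {\it actuators\/}, are fixed once and for all.

\begin{mt}
Let $\omega\subset\Omega$ be a neighbourhood of~$\p\Omega$. There are functions $\phi_0,\phi_1,\phi_2\in C(\overline\Omega)$, vanishing outside~$\omega$ and depending only on~$\Omega$ and~$\omega$, with the following property. Let $T>5\diam\Omega$, let $\gamma$, $f$, $h$ be as above, and let~$\check u$ and~$\hat u$ be any two smooth free solutions. Then there are continuous functions $\zeta_0,\zeta_1,\zeta_2$ supported in~$(0,T)$ such that the solution~$u$ of~\eqref{0.1}--\eqref{0.3} having the same initial state as~$\check u$ satisfies
$$
u(t)=\hat u(t)\quad\mbox{for all $t\ge T$}.
$$
If $\omega=\Omega$, then the same is true for every $T>0$.
\end{mt}

The theorem is proved in Section~\ref{s4} (see Theorem~\ref{t4.1}). Some smoothness of the initial state is necessary; see Remark~\ref{r4.4}. Our control is an open-loop one, and we do not claim that it is small when~$\check u$ is close to~$\hat u$. Thus the feedback result of~\cite{ADS}, which applies to data of finite energy, is not contained in the Main Theorem.

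Let us recall what was known. When~$\eta$ is an arbitrary function supported in a suitable subdomain, exact controllability of NLW for large data was proved by Dehman, Lebeau, and Zuazua~\cite{DLZ} and by Joly and Laurent~\cite{JL}, in a time depending on the size of the data. For finite-dimensional controls, the work~\cite{ADS} was followed by an explicit local feedback law of Azmi and Rodrigues~\cite{AR} and by the stabilisation results of Kalantarov and Titi~\cite{KT}. Stabilisation along trajectories is also an ingredient in the proof of mixing for NLW with localised noise~\cite{LWXZZ}. In these papers, the number of controls has to be large, and the conclusion is asymptotic.

The idea that a non-linearity can compensate for a small number of controls goes back, in the PDE context, to Agrachev and Sarychev~\cite{AS}. Their method gives approximate controllability and exact controllability in finite-dimensional projections; see~\cite{BDP} for Klein--Gordon equations on compact manifolds and~\cite{NR} for localised controls in the Navier--Stokes system. As for exact controllability with finitely many controls, there are general negative results, due to Triggiani~\cite{Tri} for linear systems and to Shirikyan~\cite{Shi} for the Euler equations. For wave and Schr\"odinger equations, positive results were obtained in one space dimension, where the linearised system leads to a solvable moment problem; see~\cite{Bea,BL,Mar,Ner}. In higher dimensions, the eigenfrequencies are too dense for that approach~\cite{AI}. We know of no earlier theorem on exact controllability of a multidimensional wave equation by finitely many scalar controls.

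\medskip
We now explain the mechanism. Each actuator is a lacunary sum of {\it blocks\/}, which are multiples of $\sum_k\chi_k(x)\cos(k\Lambda x_1)$ with $\Lambda\gg1$. A control whose frequency is close, but not equal, to~$k\Lambda$ excites a standing wave with the envelope~$\chi_k$. This wave is forced, and it disappears when the control is switched off. Different frequencies address different envelopes, so that one scalar function drives many such waves simultaneously. We divide them into a fixed {\it pump\/} and a much smaller {\it signal\/}. The mean value of the term ``pump$^2\times$\,signal'' is a slowly varying force, and it can be made to approximate a given distributed control. The cost is polynomial in the frequency of that control, and this allows for an iteration of Nash--Moser type.

Two difficulties arise. First, the mean square of the pump acts on the solution much more strongly than the signal does, so that its effect has to be compensated by the preceding block. Second, a control intended for one block also excites all the following blocks of the same actuator. We resolve both by using~$\phi_1$ and~$\phi_2$ in turn, on two adjacent time intervals. The equation is solved forward on the first interval and backward on the second. At each step, one half of the trajectory is steered towards the other half, on which the next pump has already been switched on. This gives exact controllability for an open set of initial states, and the actuator~$\phi_0$ is used to enter that set.

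Several of the tools are borrowed. Working near a pumped trajectory is a form of Coron's return method~\cite{Cor}, which was combined with the Nash--Moser theorem by Beauchard~\cite{Bea}. The assignment of independent frequencies to different directions is classical for finite-dimensional systems~\cite{Liu}. Our expansions are those of non-linear geometric optics~\cite{JR}. The approximate controllability step follows the scheme of~\cite{AS}, applied along a characteristic hyperplane; high-frequency waves were used for related purposes in~\cite{CR,NX}.

\smallskip
Section~\ref{s1} collects some standard facts. In Section~\ref{s2}, we prove exact controllability for an open set of initial states, using a description of the action of one block. That description is established in Section~\ref{s3}. The global result is proved in Section~\ref{s4}.

\subsection*{Notation}
We write $\Box=\p_t^2-\Delta$, $L^2=L^2(\Omega)$, $\HH=H_0^1(\Omega)\times L^2$, and $\varPhi_v(t)=[v(t),\p_tv(t)]$. Elements of~$L^2(\omega)$ are extended by zero. The norms $\|\cdot\|_\infty$ and $\|\cdot\|_{C^k}$ are taken with respect to all variables. For an interval~$I$, we set
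$$
\|v\|_I=\sup_{t\in I}\|\varPhi_v(t)\|_\HH.
$$

\noindent
Most of our objects depend on a large parameter. The constants~$C$ and~$C_k$ do not depend on it. An estimate involving an order of differentiation~$k$ is asserted for each fixed~$k$, when the parameter exceeds a threshold that may depend on~$k$. We write $v=O_\sigma(\delta)$ on~$I$ if
$$
\|\p_t^kv\|_I\le C_k\,\delta\,\sigma^k\quad\mbox{for all $k\ge0$}.
$$
The proofs of such estimates consist of finitely many operations. Hence, for a given order in a conclusion, the constant and the threshold depend on only finitely many of the constants in the hypotheses.

\smallskip
\noindent
For a function~$W$ of $\Theta\in\T^n=(\R/2\pi{\mathbb Z})^n$, we denote its mean value by~$\langle W\rangle$ or~$\overline W$ and set $\widetilde W=W-\langle W\rangle$.

\section{Preliminaries}
\label{s1}
Since~$\omega$ can be made smaller, it suffices to consider the following situation.

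\begin{condition}\label{c1.1}
The positive numbers $t_-$, $T_0$, and~$T$ satisfy $t_-+2T_0<T$. Moreover, either $\omega=\Omega$, or $\omega=\{x\in\Omega:\dist(x,\p\Omega)<d\}$ with a small $d>0$, and in the second case $t_->\diam\Omega$ and $T_0>2\diam\Omega$.
\end{condition}

\subsection{Cauchy problem for the non-linear equation}
\label{s1.1}
Taking $e^{\gamma t/2}u$ for the new unknown function, we reduce~\eqref{0.1} to
\begin{equation}\label{1.1}
\FF(u):=\Box u+N(u)=\eta,
\end{equation}
where $N(u)$ is a cubic polynomial in~$u$ whose coefficients are smooth functions of~$(t,x)$. Its leading coefficient is $\alpha(t)=\alpha_0e^{-\gamma t}$ with $\alpha_0>0$. This change preserves the form~\eqref{0.3} of the control. The Dirichlet condition is always understood, and we write
$$
N(u+v)-N(u)=N_1(u)v+N_2(u)v^2+\alpha v^3.
$$

The following facts are classical consequences of the energy estimate and the embedding $H^1\subset L^6$; see~\cite[Chapter~1]{Lio}. The Cauchy problem for~\eqref{1.1} is globally well posed in~$\HH$, in both time directions, and the solution depends continuously on the initial state and on $\eta\in L^2([0,T],L^2)$. If~$\eta$ is smooth, then a solution that is smooth near some instant is smooth everywhere, and it depends continuously on the data and the coefficients in the $C^\infty$ topology.

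We denote by~$\Sol$ the set of smooth free solutions on $[0,T]\times\overline\Omega$, with the $C^\infty$ topology. By elliptic regularity for the equation $\Delta u=\p_t^2u+N(u)$, a free solution belongs to~$\Sol$ as soon as $\|\p_t^ku\|_I<\infty$ for all~$k$ on some interval~$I$. Likewise, convergence in all these norms implies convergence in~$\Sol$.

\begin{lemma}\label{l1.2}
Let $I=[t_0,t_1]\subset[0,T]$, let $u\in C^\infty(I\times\overline\Omega)$ vanish on~$\p\Omega$ and satisfy $|u|\le K$, and let $g\in C^\infty(I,L^2)$ vanish near~$t_0$. Let~$v$ be the solution of
$$
\FF(u+v)-\FF(u)=g,\qquad\varPhi_v(t_0)=0.
$$
Fix $k\ge1$ and set $\varkappa=1+\|u\|_{C^k}$. Then the following assertions hold with positive constants~$c$ and~$C$ depending only on~$k$, $K$, and the equation.

{\rm(a)} If $\|g\|_{H^k(I,L^2)}\le c\,\varkappa^{-2k-1}$, then
$$
\|v\|_\infty+\sum_{j\le k}\|\p_t^jv\|_I\le C\varkappa^k\|g\|_{H^k(I,L^2)}.
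$$

{\rm(b)} If~$g$ is smooth and $|v|\le K$, then
$$
\|v\|_{H^{k+1}(I\times\Omega)}\le C\bigl(\|g\|_{H^k(I\times\Omega)}+\varkappa\|g\|_{L^2(I\times\Omega)}\bigr).
$$
\end{lemma}

\begin{proof}
(a) Set $|v|_k=\sum_{j\le k}\|\p_t^jv\|_I$. Differentiating in time and using the energy estimate, we see that the solution of $\Box v+N_1(u)v=g$ satisfies $|v|_k\le C\varkappa^k\|g\|_{H^k(I,L^2)}$. By the Leibniz rule,
$$
\|N_2(u)v^2+\alpha v^3\|_{H^k(I,L^2)}\le C\bigl(\varkappa|v|_k^2+|v|_k^3\bigr),
$$
and a similar bound holds for differences. The contraction principle gives the estimate for~$|v|_k$. The equation then bounds~$\Delta v$ in $L^\infty(I,L^2)$, and $H^2\subset L^\infty$.

(b) For functions vanishing near~$t_0$ and on the boundary, we have the standard estimate $\|v\|_{H^{k+1}}\le C\|\Box v\|_{H^k}$, the norms being taken on $I\times\Omega$. By Moser's inequalities,
$$
\|N(u+v)-N(u)\|_{H^k}\le C\bigl(\|v\|_{H^k}+\varkappa\|v\|_{L^2}\bigr).
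$$
It remains to interpolate~$H^k$ between~$L^2$ and~$H^{k+1}$ and to use the energy estimate $\|v\|_{L^2}\le C\|g\|_{L^2}$.
\end{proof}

\subsection{Linear equation with a distributed control}
\label{s1.2}
Given $I=[t_0,t_1]$ and $b\in L^\infty(I\times\Omega)$, we denote by~$G_0g$ the solution of
\begin{equation}\label{1.2}
\Box v+bv=g,\qquad v\bigr|_{\p\Omega}=0,\qquad\varPhi_v(t_0)=0.
\end{equation}
The next proposition is the only result of control theory that we use. For $\omega=\Omega$, it is proved by multiplying a solution of the homogeneous equation by a cut-off function of time. For a neighbourhood of the boundary, it is the dual form of the observability inequality for bounded potentials~\cite{FYZ,DZZ}. That inequality holds when $T_0>2\sup_{x\in\Omega}|x-x_0|$ for some $x_0\notin\overline\Omega$, and we take~$x_0$ close to~$\p\Omega$.

\begin{proposition}\label{p1.3}
Let Condition~\ref{c1.1} hold, let $I_1\subset I$ be an interval of length~$T_0$, let $t_*\in I$ lie to the right of~$I_1$, and let $|b|\le K$. Then for any $X\in\HH$ there is $g\in L^2(I_1\times\omega)$ such that $\varPhi_{G_0g}(t_*)=X$ and $\|g\|_{L^2}\le C(K)\|X\|_\HH$.
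\end{proposition}

\begin{lemma}\label{l1.4}
Let $\sigma\ge1$, let $\|\p_t^kb\|_\infty\le C_k\sigma^k$ for all~$k$, and let~$g$ vanish near~$t_0$. If $\|\p_t^kg\|_{L^2(I,L^2)}\le C_k\delta\sigma^k$ for all~$k$, then $G_0g=O_\sigma(\delta)$ on~$I$. If these bounds hold only in $L^2(I,H^{-1})$, then $G_0g=O_\sigma(\sigma^2\delta)$.
\end{lemma}

\begin{proof}
The first claim follows by induction from the energy estimate for~$\p_t^kG_0g$. For the second one, set $y=(-\Delta)^{-1}g$ and note that $G_0g=y-G_0(\p_t^2y+by)$.
\end{proof}

\subsection{Two trigonometric polynomials}
\label{s1.3}
For $k\ge1$, let~$c_k$ stand either for $\cos k\theta$ on~$\T$ or for $\cos k\theta\cos k\vartheta$ on~$\T^2$. The mean value $\langle c_kc_lc_m\rangle$ is zero unless one index is the sum of the other two. In that case it equals~$\frac14$ on~$\T$ and~$\frac1{16}$ on~$\T^2$.

\begin{lemma}\label{l1.5}
For any $\e>0$ there are finite linear combinations $P_1,P_2$ of the functions~$c_k$ such that $\langle P_1P_2\rangle=0$, $\langle P_1^2+P_2^2\rangle\le\e$, and
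$$
\bigl\langle(a_1P_1+a_2P_2)^3\bigr\rangle=a_1^2a_2\quad\mbox{for all $a_1,a_2\in\R$}.
$$
\end{lemma}

\begin{proof}
Let~$P_i'$ be the sum of the~$c_k$ with $k\le4H$ and $k\equiv i\pmod4$. Considering residues modulo~$4$, we see that $P_1'P_2'$, $(P_1')^3$, $P_1'(P_2')^2$, and~$(P_2')^3$ have zero mean. On the other hand, $m:=3\langle(P_1')^2P_2'\rangle\ge cH^2$ and $\langle(P_i')^2\rangle\le H$. It suffices to take $P_i=m^{-1/3}P_i'$ with a large~$H$.
\end{proof}

\section{Exact controllability for an open set of states}
\label{s2}

\subsection{Statement and scheme of the proof}
\label{s2.1}
\begin{theorem}\label{t2.1}
Under Condition~\ref{c1.1}, there are $\phi_1,\phi_2\in C(\overline\Omega)$, vanishing outside~$\omega$ and depending only on~$\Omega$ and~$\omega$, with the following property. For any $\hat u\in\Sol$ there is a non-empty open set ${\cal U}\subset\Sol$ such that, for every $u^-\in{\cal U}$, one can find continuous functions $\zeta_1,\zeta_2$ supported in~$(t_-,T)$ and a solution of $\FF(u)=\zeta_1\phi_1+\zeta_2\phi_2$ which is equal to~$u^-$ near~$t_-$ and to~$\hat u$ near~$T$.
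\end{theorem}

Let $t_*=(t_-+T)/2$ and $D=[t_*-\ell,t_*+\ell]$, with $\ell>0$ small. We fix a function $\tau\in C_0^\infty(t_-,t_*-\ell)$ equal to~$1$ near a closed interval~$I_1$ of length~$T_0$. The control~$\zeta_1$ will be supported in~$\supp\tau$, and~$\zeta_2$ in the mirror image of this set with respect to~$t_*$.

We shall construct a sequence of controlled solutions~$U_q$. For odd~$q$ they are issued from~$u^-$ at time~$t_-$, and for even~$q$ they are issued from~$\hat u$ at time~$T$. The solution~$U_q$ is obtained from~$U_{q-2}$ by adding one block to the actuator and one term to the control, in such a way that $\|U_q-U_{q-1}\|_D\to0$. In Subsections~\ref{s2.2} and~\ref{s2.3}, we describe one step on the interval $I=[t_-,t_*+\ell]$. The statements and their proofs remain valid when the direction of time is reversed.

\subsection{Construction of the actuators and the controls}
\label{s2.2}
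For a large integer~$\lambda$, we set
\begin{equation}\label{2.1}
\Lambda=\lambda^{42},\qquad\nu=\Lambda\,(1+\lambda^{-20})^{1/2}.
\end{equation}
No attempt is made to optimise the exponents. To functions $\chi_1,\dots,\chi_n\in C_0^\infty(\omega)$ with $n\le\lambda$ and amplitudes $a_1(t),\dots,a_n(t)$ we associate a block and a control:
\begin{equation}\label{2.2}
B(x)=\lambda^{-2}\sum_{k=1}^n\chi_k(x)\cos(k\Lambda x_1),\qquad
Z(t)=-\lambda^{66}\sum_{k=1}^nk^2a_k(t)\cos(k\nu t).
\end{equation}

Let~$\mu_1$ be a large integer and let
$$
\lambda_q=\mu_q^{90},\qquad\mu_{q+1}=\lambda_q^{1000},\qquad q\ge1.
$$
When~$q$ is fixed, we write $\mu=\mu_q$ and $\lambda=\lambda_q$. Choose $\chi\in C_0^\infty(\omega)$ such that $0\le\chi\le1$, $\chi=1$ at the points of~$\omega$ with $\dist(x,\p\omega)\ge\mu^{-21}$, and $\|\chi\|_{C^k}\le C_k\mu^{21k}$. Fix an open cube containing~$\overline\Omega$ and its real orthonormal trigonometric basis. Let $e_1,\dots,e_J$ be the elements of the basis with frequencies at most~$\mu^{28}$, and let~$\Pi$ be the orthogonal projection onto their span. Then $2J\le C\mu^{84}\le\lambda$. We claim that
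\begin{equation}\label{2.3}
\|g-\chi^3\Pi g\|_{H^{-1}}\le C\mu^{-7}\|g\|_{L^2}\quad\mbox{for $g\in L^2(\omega)$}.
\end{equation}
Indeed, for $\varphi$ in the unit ball of~$H_0^1$, we have
$$
(g-\chi^3\Pi g,\varphi)=\bigl(g,(1-\chi^3)\varphi\bigr)+\bigl(g,(1-\Pi)(\chi^3\varphi)\bigr).
$$
By H\"older's inequality, $\|(1-\chi^3)\varphi\|_{L^2(\omega)}\le C\mu^{-7}\|\varphi\|_{L^6}$, while the norm of $(1-\Pi)(\chi^3\varphi)$ does not exceed $C\mu^{-28}\|\chi^3\varphi\|_{H^1}\le C\mu^{-7}$.

Let~$B_q$ be the block~\eqref{2.2} with $n=2J$ and
$$
\chi_j=\chi,\qquad\chi_{J+j}=\chi e_j,\qquad1\le j\le J.
$$
Since $\|B_q\|_{C^k}\le C_k\lambda_q^{44k-1}$, the series
$$
\phi_1=\sum_{q\ {\rm odd}}B_q,\qquad\phi_2=\sum_{q\ {\rm even}}B_q
$$
converge uniformly. We denote their partial sums by $\phi^{(q)}=B_q+B_{q-2}+\cdots$.

We next define the controls. Let us write $g\in\GG_\sigma(\delta)$ if $g\in C^\infty(\R,L^2(\omega))$, $g(t)=0$ whenever $\tau(t)\ne1$, and $\|\p_t^kg\|_{L^2(I,L^2)}\le C_k\delta\sigma^k$ for all~$k$. For such a function~$g$, let $Z_g=Z_{q,g}$ be the control~\eqref{2.2} with the amplitudes
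\begin{equation}\label{2.4}
a_j=\lambda^{-84}\tau(t),\qquad
a_{J+j}=-\frac{16\,\lambda^{168}\,(g(t),e_j)}{3\alpha(t)(J-j+1)},\qquad1\le j\le J.
\end{equation}
The first group of amplitudes is the pump, and the second is the signal. The following proposition, proved in Section~\ref{s3}, says that the signal acts like the distributed force~$g$.

\begin{proposition}\label{p2.2}
Let $1\le\sigma\le\mu^3$, let~$\zeta(t)$ be a smooth function supported in~$\supp\tau$, and let~$U$ be a smooth solution of $\FF(U)=\zeta\phi^{(q-2)}$ on~$I$. Assume that
\begin{equation}\label{2.5}
\|U\|_{C^k}+\|\zeta\|_{C^k}\le C_k\sigma^k\quad\mbox{for all $k\ge0$}.
\end{equation}
For $g\in\GG_\sigma(\lambda^{-400})$, denote by~$U[g]$ the solution of $\FF(u)=(\zeta+Z_g)\phi^{(q)}$ that is equal to~$U$ near~$t_-$. Then the following properties hold as $q\to\infty$.
\begin{description}
\item[Smallness.]
We have $\|U[g]-U\|_\infty\le\lambda^{-1}$, and $U[g]-U=O_\sigma(\lambda^{-1})$ to the right of~$\supp\tau$.
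\item[Linear response.]
Let $g'\in\GG_\sigma(\delta)$, where $\lambda^{-m}\le\delta\le\lambda^{-400}$ for a fixed~$m$, and let~$G_0$ be defined by~\eqref{1.2} with $b=N_1(U)$. Then
\begin{equation}\label{2.6}
U[g+g']-U[g]=G_0g'+O_\sigma(\delta/\mu)\quad\mbox{on $D$}.
\end{equation}
\end{description}
\end{proposition}

\subsection{Reduction of the error by one block}
\label{s2.3}
Relation~\eqref{2.6} has a relative error~$\mu^{-1}$. By using it finitely many times, we can reach the much higher precision required by the next block.

\begin{proposition}\label{p2.3}
Let~$U$ and~$\zeta$ be as in Proposition~\ref{p2.2} with $\sigma=\mu$. Let~$Y$ be a smooth free solution on~$D$ such that
$$
|Y|\le C,\qquad Y=O_\mu(\mu),\qquad\|Y-U[0]\|_D\le\mu_{q+1}^{-1}.
$$
Then, for large~$q$, there is $g\in\GG_{\mu^3}(\lambda^{-400})$ for which
\begin{equation}\label{2.7}
\|Y-U[g]\|_D\le\tfrac12\mu_{q+2}^{-1}.
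\end{equation}
Moreover, with constants~$C_k^*$ that do not depend on~$U$, $\zeta$, $Y$, and~$q$, we have
\begin{equation}\label{2.8}
\|Z_g\|_{C^k}\le C_k^*\lambda^{44k-1}\quad\mbox{for all $k\ge0$}.
\end{equation}
\end{proposition}

\begin{proof}
{\it Step~1. Setting up an induction}.
Let $L=90000^2$, so that $\mu_{q+2}=\mu^L$. For $0\le i\le L$, set
$$
\sigma_i=\mu^{2+i/L},\qquad\delta_i=\lambda^{-400}\mu^{-i},\qquad
D_i=\bigl\{t:|t-t_*|\le\ell\bigl(1-\tfrac i{2L}\bigr)\bigr\}.
$$
We shall construct $g_i\in\GG_{\sigma_i}(\delta_0)$ such that
\begin{equation}\label{2.9}
y_i:=Y-U[g_i]=O_{\sigma_i}(\delta_i)\quad\mbox{on $D_i$}.
\end{equation}
Take $g_0=0$. By~\eqref{2.5} and the smallness property, $y_0=O_\mu(\mu)$, while $\|y_0\|_D\le\lambda^{-1000}$. The interpolation inequality for derivatives gives $\|\p_t^ky_0\|_D\le C_k\lambda^{-500}\mu^{k+1/2}$, which implies~\eqref{2.9} for $i=0$.

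\smallskip
{\it Step~2. Distributed control}.
Suppose that~$g_i$ is constructed. By Proposition~\ref{p1.3}, there is $\xi\in L^2(I_1\times\omega)$ such that $v=G_0\xi$ satisfies
$$
\varPhi_v(t_*)=\varPhi_{y_i}(t_*),\qquad\|\xi\|_{L^2}+\|v\|_I\le C\delta_i.
$$
On~$D_i$ we have $\Box v+bv=0$ and
$$
\Box y_i+by_i=\bigl(N_1(U)-N_1(U[g_i])\bigr)y_i-N_2(U[g_i])y_i^2-\alpha y_i^3.
$$
The right-hand side is bounded in~$L^2$ by $C\delta_i/\lambda$. Hence,
\begin{equation}\label{2.10}
\|v-y_i\|_{D_i}\le C\delta_i/\lambda.
\end{equation}

{\it Step~3. Smoothing in time}.
Fix $\varphi\in C_0^\infty(-1,1)$ with integral~$1$ whose moments of orders $1,\dots,L$ vanish. Write $\sigma=\sigma_{i+1}$ and let~$\mathsf M$ be the convolution in time with $\sigma\varphi(\sigma t)$. We set
$$
g'={\mathsf M}\xi\in\GG_\sigma(\delta_i),\qquad g_{i+1}=g_i+g'.
$$
By~\eqref{2.6}, on~$D_{i+1}$ we have
$$
y_{i+1}=(y_i-{\mathsf M}y_i)+{\mathsf M}(y_i-v)+({\mathsf M}v-G_0g')+O_\sigma(\delta_i/\mu).
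$$
Each of the three terms is $O_\sigma(\delta_i/\mu)$. For the first one, this follows from~\eqref{2.9}, Taylor's formula, and the relation $(\sigma_i/\sigma)^L=\mu^{-1}$. For the second, it follows from~\eqref{2.10}. The third term equals~$G_0z$, where
$$
z(t)=\bigl(b\,{\mathsf M}v-{\mathsf M}(bv)\bigr)(t)
=\int\sigma\varphi\bigl(\sigma(t-t')\bigr)\bigl(b(t)-b(t')\bigr)v(t')\,dt'.
$$
Since $\|\p_t^kb\|_\infty\le C_k\mu^k$, we have $\|\p_t^kz(t)\|_{L^2}\le C_k(\mu/\sigma)\delta_i\sigma^k$. As $\sigma\ge\mu^2$, Lemma~\ref{l1.4} gives the required bound. This completes the induction.

\smallskip
{\it Step~4. Conclusion}.
Let $g=g_L$. The function~$y_L$ is the difference of two bounded free solutions on~$D$. The energy estimate and~\eqref{2.9} thus give $\|y_L\|_D\le C\delta_L$, and~\eqref{2.7} follows. Furthermore, $g$ is a sum of~$L$ convolutions of functions whose $L^2$ norms are less than~$\lambda^{-399}$ for large~$q$. Therefore all the amplitudes~\eqref{2.4} satisfy $\|a_j\|_{C^k}\le C_k^*\lambda^{k-84}$, with constants depending only on $\varphi$, $\tau$, and~$\alpha$. This implies~\eqref{2.8}.
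\end{proof}

\subsection{Proof of Theorem~\ref{t2.1}}
\label{s2.4}
{\it Step~1. Induction}.
Let $u^-\in\Sol$ and let~$q_1$ be a large odd integer. We set
$$
U_{q_1-2}=u^-,\qquad U_{q_1-1}=\hat u,\qquad\zeta^{(q_1-2)}=\zeta^{(q_1-1)}=0.
$$
For $q\ge q_1$, we shall define
$$
U_q=U_{q-2}[g_q],\qquad\zeta^{(q)}=\zeta^{(q-2)}+Z_{q,g_q},
$$
using the block~$B_q$ and the forward or backward direction of time according as~$q$ is odd or even. Thus, $\FF(U_q)=\zeta^{(q)}\phi^{(q)}$. We also set $V_q=U_{q-2}[0]$; this is the solution in which only the pump of the $q^{\text{th}}$ block is switched on.

Suppose that $U_p$ is constructed for $q_1\le p<q$, that $\|U_p-U_{p-2}\|_\infty\le\lambda_p^{-1}$ and~\eqref{2.8} hold for these~$p$, and that
\begin{equation}\label{2.11}
\|V_q-U_{q-1}\|_D\le\tfrac12\mu_{q+1}^{-1}.
\end{equation}
Each~$U_p$ differs from~$u^-$ or~$\hat u$ by at most~$1$. Applying Lemma~\ref{l1.2}\,(b) with $u=u^-$ or $u=\hat u$, together with the embedding $H^{k+3}\subset C^k$, we get $\|U_p\|_{C^k}\le C_k\lambda_p^{44(k+2)}$. Hence,
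\begin{equation}\label{2.12}
\|U_p\|_{C^k}+\|\zeta^{(p)}\|_{C^k}\le C_k\mu_{p+1}^k\quad\mbox{for $p<q$, $k\ge0$}.
\end{equation}
Here~$C_k$ does not depend on~$p$, $q$, and~$q_1$, and it depends on~$u^-$ only through a bound for its $C^{k+2}$ norm. In particular, the constants do not accumulate from one step to the next.

Let us apply Proposition~\ref{p2.2} to the block~$B_{q+1}$, with $U=U_{q-1}$ and $\sigma=\mu_q$. We see that~$V_{q+1}$ is bounded, that $V_{q+1}=O_{\mu_q}(\mu_q)$ on~$D$, and that
$$
\|V_{q+1}-U_{q-1}\|_D\le C\lambda_{q+1}^{-1}\le\tfrac12\mu_{q+1}^{-1}.
$$
In view of~\eqref{2.11}, Proposition~\ref{p2.3} applies to the block~$B_q$, with $U=U_{q-2}$ and $Y=V_{q+1}$. It provides~$g_q$, and~\eqref{2.7} is precisely~\eqref{2.11} with~$q$ replaced by~$q+1$. The other two induction hypotheses follow from the smallness property and~\eqref{2.8}.

This argument uses~\eqref{2.12} only up to a fixed finite order. There are therefore integers~$k_0$ and~$q_0$ such that the induction can be carried out for all $q\ge q_1$, provided that $q_1\ge q_0$ and
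\begin{equation}\label{2.13}
\|u^--\hat u\|_{C^{k_0}}<1,\qquad\|V_{q_1}-\hat u\|_D<\tfrac12\mu_{q_1+1}^{-1}.
\end{equation}

{\it Step~2. The open set}.
For a fixed~$q_1$, the function~$V_{q_1}$ is the solution issued from~$u^-$ with the force $Z_{q_1,0}\phi^{(q_1)}$, which does not depend on~$u^-$. Thus~\eqref{2.13} defines an open set ${\cal U}\subset\Sol$. To see that it is not empty, solve the equation with this force backward in time, starting from~$\hat u$ on~$D$. Near~$t_-$, the result coincides with some $u^\circ\in\Sol$. We apply the smallness property in the backward direction, with $U=\hat u$, $\zeta=0$, and $\sigma=1$. It shows that $u^\circ\to\hat u$ in~$\Sol$ as $q_1\to\infty$. For $u^-=u^\circ$, the second norm in~\eqref{2.13} is zero. Hence $u^\circ\in{\cal U}$ for a sufficiently large~$q_1$, which we now fix.

\smallskip
{\it Step~3. Passage to the limit}.
By~\eqref{2.8}, the functions~$\zeta^{(q)}$ with odd and even~$q$ converge uniformly to some limits~$\zeta_1$ and~$\zeta_2$. The forces $\zeta^{(q)}\phi^{(q)}$ converge uniformly to~$\zeta_1\phi_1$ and~$\zeta_2\phi_2$, respectively. Hence the two subsequences of~$\{U_q\}$ converge in the energy norm to the corresponding solutions on $[t_-,t_*+\ell]$ and $[t_*-\ell,T]$. Since $\|U_q-U_{q-1}\|_D\le\mu_{q+1}^{-1}$, the two limits coincide on~$D$. Together they form the required solution.\qed

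\section{Averaging}
\label{s3}
We first justify an asymptotic expansion for solutions with a rapidly oscillating force. We then use it to prove Proposition~\ref{p2.2}. The expansion will be needed twice more in Section~\ref{s4}.

\subsection{Two-scale expansions}
\label{s3.1}
Let $I=[t_0,t_1]$, let~$\lambda$ be a large integer, and let $1\le\sigma\le\lambda$. A {\it profile\/} is a real trigonometric polynomial $W=\sum_{\bf k}W_{\bf k}(t,x)e^{i{\bf k}\cdot\Theta}$ with coefficients in $C^\infty(I\times\overline\Omega)$. We write $W\in\CC(\delta)$ if its degree is at most~$C\lambda$ and
$$
\sum_{\bf k}\|\p_t^j\p_x^\beta W_{\bf k}\|_\infty\le C_{j,\beta}\,\delta\,\sigma^j\lambda^{|\beta|}\quad\mbox{for all $j$ and $\beta$}.
$$
Clearly, $\CC(\delta)\,\CC(\delta')\subset\CC(\delta\delta')$. If $b\in\CC(1)$ and $g\in\CC(\delta)$ do not depend on~$\Theta$, and~$g$ vanishes near~$t_0$, then
\begin{equation}\label{3.1}
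G_0g\in\CC(\lambda^2\delta).
\end{equation}
Indeed, let $v=G_0g$. Lemma~\ref{l1.4} and elliptic regularity for the equation $\Delta v=\p_t^2v+bv-g$ give, by induction on~$n$, the bounds $\|\p_t^jv(t)\|_{H^n}\le C_{j,n}\delta\sigma^j\lambda^n$. It remains to use the embedding $H^2\subset L^\infty$.

We shall substitute a linear function of~$(t,x)$ for~$\Theta$ and denote the result by~$W^\flat$. Then $\Box(W^\flat)=((Q+E)W)^\flat$, where the operators~$Q$ and~$E$ are specified below. They commute with taking the mean value, and $Q=0$ and $E=\Box$ on functions independent of~$\Theta$. We set $\FF^\sharp(W)=(Q+E)W+N(W)$. In each of the following two cases, we fix a compact set $\OO\subset(t_0,t_1)\times\Omega$ and define an operator~$G_1$ acting in the space of zero-mean profiles supported in~$\OO$. The numbers~$\Lambda$ and~$\nu$ are given by~\eqref{2.1}.

\smallskip
{\it Case~I: non-resonant phases}. Here $\Theta=(\theta,\vartheta)=(\nu t,\Lambda x_1)$, the set~$\OO$ is arbitrary and may depend on~$\lambda$, and
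$$
Q=\nu^2\p_\theta^2-\Lambda^2\p_\vartheta^2,\qquad
E=\Box+2\nu\p_\theta\p_t-2\Lambda\p_\vartheta\p_{x_1}.
$$
The operator~$Q$ multiplies $e^{i(k\theta+n\vartheta)}$ by
\begin{equation}\label{3.2}
\lambda^{64}\bigl(\lambda^{20}n^2-(\lambda^{20}+1)k^2\bigr).
\end{equation}
Since $\lambda^{20}+1$ is not a square, the expression in brackets is a non-zero integer for $(k,n)\ne0$. We set $G_1=Q^{-1}$. This operator gains a factor~$\lambda^{-64}$, while~$E$ loses at most~$\lambda^{44}$.

\smallskip
{\it Case~II: a characteristic phase}. Let $s=(t-x_1)/2$, $r=(t+x_1)/2$, and $y=(x_2,x_3)$, so that $\Box=\p_s\p_r-\Delta_y$. Here $\Theta=\theta=\Lambda s$, $Q=\Lambda\p_\theta\p_r$, and $E=\Box$. We fix $\kappa\in C_0^\infty(\Omega)$ equal to~$1$ near $\Omega\setminus\omega$ and assume that $\OO=\{(t,x):s\in\Sigma,\ x\in\supp\kappa\}$ for a compact interval~$\Sigma$. We set
$$
G_1W=\Lambda^{-1}\kappa\int_{-\infty}^r\p_\theta^{-1}W\,dr',
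$$
the integral being taken at fixed~$(s,y)$. Then $QG_1W=W$ for $x\in\Omega\setminus\omega$.

\smallskip
In both cases,
\begin{equation}\label{3.3}
\mbox{$G_1$ and $G_1E$ map $\CC(\delta)$ to $\CC(\lambda^{-20}\delta)$}.
\end{equation}

Let $W\in\CC(1)$ vanish on~$\p\Omega$, and let~$F$ be a profile. Suppose that~$\widetilde W$ and~$\widetilde F$ are supported in~$\OO$ and that $R=F-\FF^\sharp(W)$ satisfies
\begin{equation}\label{3.4}
\langle R\rangle=0,\qquad w:=G_1R\in\CC(\delta),\quad\mbox{where $\delta\le\lambda^{-6}$}.
\end{equation}
Set $\NN(v)=N(W+v)-N(W)$ and $b=\langle N_1(W)\rangle$. We define profiles $v^i=\overline v^{\,i}+\widetilde v^{\,i}$ by $v^0=0$ and
\begin{equation}\label{3.5}
\widetilde v^{\,i+1}=w-G_1\bigl(E\widetilde v^{\,i}+\widetilde{\NN(v^i)}\bigr),\qquad
\overline v^{\,i+1}=-G_0\bigl(\langle\NN(v^i)\rangle-b\,\overline v^{\,i}\bigr).
\end{equation}

\begin{proposition}\label{p3.1}
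Under the above hypotheses, $v^i\in\CC(\lambda^3\delta)$ and $\supp\widetilde v^{\,i}\subset\OO$ for each~$i$. Moreover, for any~$k$ and~$m$ and any sufficiently large~$i$, the solution~$u$ of $\FF(u)=F^\flat+\eta^i$ that is equal to~$W^\flat$ near~$t_0$ satisfies
\begin{equation}\label{3.6}
\|u-(W+v^i)^\flat\|_{C^k}\le\lambda^{-m}\quad\mbox{for large $\lambda$}.
\end{equation}
Here $\eta^i=0$ in Case~I. In Case~II, $\eta^i$ is a smooth function supported in~$\OO$ and vanishing for $x\in\Omega\setminus\omega$.
\end{proposition}

\begin{proof}
The assertion about supports follows by induction, because~$W$ and~$v^i$ do not depend on~$\Theta$ outside~$\OO$. Let $d^i=v^{i+1}-v^i$ and $\e_i=\delta\lambda^{-i}$. We claim that
\begin{equation}\label{3.7}
\widetilde d^{\,i}\in\CC(\e_i),\qquad\overline d^{\,i}\in\CC(\lambda^3\e_i).
\end{equation}
This is true for $i=0$, since $d^0=w$. Suppose that it holds up to~$i$. Then $v^i,v^{i+1}\in\CC(\lambda^3\delta)\subset\CC(\lambda^{-3})$, whence
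$$
\NN(v^{i+1})-\NN(v^i)-N_1(W)d^i\in\CC(\e_i).
$$
By~\eqref{3.3}, we get $\widetilde d^{\,i+1}\in\CC(\lambda^{-17}\e_i)$. Furthermore,
$$
\langle N_1(W)d^i\rangle-b\,\overline d^{\,i}=\langle N_1(W)\widetilde d^{\,i}\rangle\in\CC(\e_i),
$$
and~\eqref{3.1} gives $\overline d^{\,i+1}\in\CC(\lambda^2\e_i)$. This proves~\eqref{3.7}.

It follows from~\eqref{3.5} that
$$
\FF^\sharp(W+v^i)=F+(QG_1-1)\bigl(R-E\widetilde v^{\,i}-\widetilde{\NN(v^i)}\bigr)
-Q\widetilde d^{\,i}-(\Box+b)\overline d^{\,i}.
$$
We obtain~$\eta^i$ from the second term on the right-hand side by substituting the phases. The last two terms belong to $\CC(\lambda^{86-i})$ and vanish near~$t_0$. After the substitution, their $C^n$ norms are at most $C_n\lambda^{86-i+44n}$. The function $(W+v^i)^\flat$ is uniformly bounded, and its $C^n$ norm is at most $C_n\lambda^{44n}$. If~$i$ is large, then Lemma~\ref{l1.2}\,(a) shows that $|u-(W+v^i)^\flat|\le1$. Lemma~\ref{l1.2}\,(b) now gives~\eqref{3.6}.
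\end{proof}

\subsection{Action of one block}
\label{s3.2}
In this subsection we are in Case~I, and $c_k=\cos k\theta\cos k\vartheta$. Let~$B^\sharp$ and~$Z^\sharp$ be the profiles obtained from~\eqref{2.2} by writing~$\vartheta$ for~$\Lambda x_1$ and~$\theta$ for~$\nu t$. The next lemma shows that each frequency of the control selects one term of the block.

\begin{lemma}\label{l3.2}
Let $\phi,\chi_k\in C_0^\infty(\omega)$ belong to~$\CC(1)$, and let $a_k\in C_0^\infty(t_0,t_1)$ belong to~$\CC(\e)$, uniformly in $k\le n\le\lambda$. Then
$$
G_1\bigl(Z^\sharp(\phi+B^\sharp)\bigr)-\sum_{k=1}^na_k\chi_kc_k\in\CC(\lambda^{-15}\e).
$$
\end{lemma}

\begin{proof}
On the harmonics $(\pm k,\pm k)$, the number~\eqref{3.2} equals $-\lambda^{64}k^2$, so that the diagonal terms of~$Z^\sharp B^\sharp$ give exactly the sum in the statement. On all the other harmonics that occur, its absolute value is at least~$\frac12\lambda^{84}$. It remains to note that $Z^\sharp\in\CC(\lambda^{69}\e)$ and $\phi+B^\sharp\in\CC(1)$.
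\end{proof}

\begin{proof}[Proof of Proposition~\ref{p2.2}]
{\it Step~1. Smallness}.
We apply Proposition~\ref{p3.1} with $W=U$ and $F=(\zeta+Z_g^\sharp)(\phi^{(q-2)}+B_q^\sharp)$. Note that $U$, $\zeta$, and~$\phi^{(q-2)}$ belong to~$\CC(1)$. The profile $R=F-\zeta\phi^{(q-2)}$ has zero mean, and
$$
w=G_1R=w_0+w_p+w_g.
$$
Here $w_0=G_1(\zeta B_q^\sharp)$, while~$w_p$ and~$w_g$ come from the pump and the signal, and~$w_g$ is linear in~$g$. By~\eqref{3.2}, $w_0\in\CC(\lambda^{-85})$. If $g'\in\GG_\sigma(\delta)$, then $(g'(t),e_j)\in\CC(\lambda\delta)$, so that the corresponding signal amplitudes belong to $\CC(\lambda^{169}\delta)$. Denoting them by~$a'_{J+j}$ and using Lemma~\ref{l3.2}, we obtain
\begin{equation}\label{3.8}
\begin{aligned}
w_p-\lambda^{-84}\tau\chi\sum_{j=1}^Jc_j&\in\CC(\lambda^{-99}),&\qquad w_p&\in\CC(\lambda^{-83}),\\
w_{g'}-\chi\sum_{j=1}^Ja'_{J+j}e_jc_{J+j}&\in\CC(\lambda^{154}\delta),&\qquad w_{g'}&\in\CC(\lambda^{170}\delta).
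\end{aligned}
\end{equation}
In particular, $w_g,w_{g'}\in\CC(\lambda^{-230})$ and $w\in\CC(\lambda^{-83})$. Thus $v^i\in\CC(\lambda^{-80})$. Since $v^i=\overline v^{\,i}$ to the right of~$\supp\tau$, the smallness property follows from~\eqref{3.6}.

\smallskip
{\it Step~2. Multilinear expansion}.
Fix $i\ge2$. By~\eqref{3.5}, $\overline v^{\,i}$ is a finite sum of expressions that are multilinear in~$w$. Each of them is built from~$n$ copies of~$w$ by means of products, multiplication by $N_1(U)$, $N_2(U)$, or~$\alpha$, passage to the mean or the oscillating part, and the operators $G_0$, $G_1$, and~$G_1E$. Since $b=N_1(U)$, the second relation in~\eqref{3.5} reads
$$
\overline v^{\,i+1}=-G_0\bigl\langle N_2(U)(v^i)^2+\alpha(v^i)^3\bigr\rangle.
$$
Hence~$G_0$ is always applied to a product of at least two factors, and it occurs at most $n-1$ times. Suppose that~$G_1$ and~$G_1E$ occur~$l$ times in all, and that the~$n$ arguments belong to $\CC(\e_1),\dots,\CC(\e_n)$. By~\eqref{3.1} and~\eqref{3.3}, the expression belongs to
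\begin{equation}\label{3.9}
\CC\bigl(\lambda^{2(n-1)-20l}\e_1\cdots\e_n\bigr).
\end{equation}

When~$g$ is replaced by $g+g'$, the increment of~$\overline v^{\,i}$ is a sum of such expressions, with arguments taken from $w_0,w_p,w_g,w_{g'}$ and at least one of them equal to~$w_{g'}$. Every additional argument improves~\eqref{3.9} by at least a factor~$\lambda^{-81}$. We sort the terms according to the remaining $n-1$ arguments.
\begin{itemize}
\item
If one of them is~$w_g$ or~$w_{g'}$, then the term belongs to $\CC(\lambda^{2-230+170}\delta)$. In the other cases below, all of them are equal to~$w_0$ or~$w_p$.
\item
If~$w_p$ occurs at most once, then the term is zero. Indeed, the frequencies~$k$ with respect to~$\theta$ satisfy $k=0$ in~$w_0$, $|k|\le J$ in~$w_p$, and $|k|>J$ in~$w_{g'}$. Our linear operations do not change frequencies, so that the mean value vanishes.
\item
If~$w_p$ occurs at least twice and $n\ge4$, then the term belongs to the class $\CC(\lambda^{6-249+170}\delta)$.
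\item
If $n=3$, $w_p$ occurs twice, and $l\ge1$, then the term belongs to the class $\CC(\lambda^{4-20-166+170}\delta)=\CC(\lambda^{-12}\delta)$.
\end{itemize}
For $n=3$ and $l=0$, the only expressions are $-G_0\langle\alpha w^3\rangle$ and a multiple of $G_0\langle N_2(U)w\,G_0\langle N_2(U)w^2\rangle\rangle$. The latter is zero, because $\langle w\rangle=0$. Thus the increment of~$\overline v^{\,i}$ is equal to $-3G_0\langle\alpha w_p^2w_{g'}\rangle$ modulo $\CC(\lambda^{-12}\delta)$.

\smallskip
{\it Step~3. The main term}.
We have $\langle(c_1+\dots+c_J)^2c_{J+j}\rangle=(J-j+1)/16$. It follows from~\eqref{2.4} and~\eqref{3.8} that
$$
3\alpha\langle w_p^2w_{g'}\rangle+\chi^3\Pi g'\in\CC(\lambda^{-12}\delta).
$$
Since $\delta\ge\lambda^{-m}$, the remainder in~\eqref{3.6} is negligible at any given order if~$i$ is large. Using~\eqref{3.1}, we conclude that
$$
U[g+g']-U[g]=G_0(\chi^3\Pi g')+O_\sigma(\lambda^{-9}\delta)\quad\mbox{on $D$}.
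$$
Finally, by~\eqref{2.3} and Lemma~\ref{l1.4}, we have $G_0(g'-\chi^3\Pi g')=O_\sigma(\sigma^2\mu^{-7}\delta)$. As $\sigma\le\mu^3$, this proves~\eqref{2.6}.
\end{proof}

\section{Main result: global exact controllability}
\label{s4}
In view of the reduction made in Section~\ref{s1}, the Main Theorem is a consequence of the following statement.

\begin{theorem}\label{t4.1}
Under Condition~\ref{c1.1}, there are $\phi_0,\phi_1,\phi_2\in C(\overline\Omega)$, vanishing outside~$\omega$ and depending only on~$\Omega$ and~$\omega$, with the following property. For any $\check u,\hat u\in\Sol$ there are continuous functions $\zeta_0,\zeta_1,\zeta_2$ supported in~$(0,T)$ such that the solution
$$
u\in C([0,T],H_0^1)\cap C^1([0,T],L^2)
$$
of~\eqref{1.1}, \eqref{0.3} with $\varPhi_u(0)=\varPhi_{\check u}(0)$ satisfies $\varPhi_u(T)=\varPhi_{\hat u}(T)$.
\end{theorem}

Let us fix~$\check u$. For $\eta\in C_0^\infty((0,t_-),L^2)$, consider the solution of $\FF(u)=\eta$ equal to~$\check u$ near $t=0$. Differentiating the equation in time, we see that all its time derivatives have finite energy. Hence, for $t\ge t_-$, it coincides with an element of~$\Sol$, which we denote by~$\RR(\eta)$. By Lemma~\ref{l1.2}\,(a), the map~$\RR$ is continuous at every smooth~$\eta$, with respect to convergence in all the spaces $H^k([0,t_-],L^2)$. We shall prove that the solutions $\RR(\zeta_0\phi_0)$ are dense in~$\Sol$. In this section, the results of Section~\ref{s3} are applied with $I=[0,T]$ and $\sigma=1$.

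\subsection{Approximate controllability by a distributed force}
\label{s4.1}
Let~$\VV_\omega$ be the space of smooth functions on $[0,T]\times\overline\Omega$ that have compact support in $t\in(0,t_-)$ and vanish for $x\in\Omega\setminus\omega$.

\begin{proposition}\label{p4.2}
The set $\RR(\VV_\omega)$ is dense in~$\Sol$.
\end{proposition}

\begin{proof}
If $\omega=\Omega$, then~$\check u$ can be joined to any element of~$\Sol$ with the help of a cut-off function of time. We thus assume that $t_->\diam\Omega$ and use the coordinates $(s,r,y)$ of Case~II.

\smallskip
{\it Step~1. A chain of spaces}.
Choose an open interval~$\Sigma_0$ such that $0<t<t_-$ whenever $s\in\overline\Sigma_0$ and $x\in\overline\Omega$. Let~$\VV$ be the space of smooth forces with compact support in $s\in\Sigma_0$. Using a cut-off function of~$s$, we see that $\RR(\VV)=\Sol$. Set $\rho(r)=\int_0^re^{-\gamma r'}dr'$. For $j\ge0$, let~$\VV_j$ consist of those $g\in\VV$ that have the form
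$$
g=e^{-\gamma r}\sum_{i<j}\psi_i(s,y)\rho(r)^i\quad\mbox{for $x\in\Omega\setminus\omega$},
\qquad\psi_i\in C_0^\infty(\Sigma_0\times\R^2).
$$
Then $\VV_0\subset\VV_\omega$. Since~$\rho$ is a smooth change of variable, the Weierstrass theorem shows that the union of the~$\VV_j$ is dense in~$\VV$ in the $C^\infty$ topology. It therefore suffices to prove that $\RR(\VV_{j+1})$ is contained in the closure of~$\RR(\VV_j)$.

\smallskip
{\it Step~2. Passing from~$\VV_{j+1}$ to~$\VV_j$}.
Let us write $g\in\VV_{j+1}$ in the form $g=g_1+\kappa^3e^{-\gamma r}\psi\rho^j$, where $g_1\in\VV_j$ and $\psi\in C_0^\infty(\Sigma_0\times\R^2)$. Choose $\psi_*\in C_0^\infty(\Sigma_0)$ with $\psi_*\psi=\psi$. Given $\e>0$, take $P_1(\theta)$ and~$P_2(\theta)$ from Lemma~\ref{l1.5} and set
$$
z=\kappa\bigl(\psi_*P_1-\alpha_0^{-1}e^{\gamma s}\psi\rho^jP_2\bigr).
$$
Then $\alpha\langle z^3\rangle=g_1-g$, and $\langle z^2\rangle\to0$ in~$C^\infty$ as $\e\to0$. Let~$u_\e$ be the solution of
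\begin{equation}\label{4.1}
\FF(u_\e)+\langle z^2\rangle N_2(u_\e)=g
\end{equation}
that is equal to~$\check u$ near $t=0$. This equation has the same form as~\eqref{1.1}, and $u_\e\to\RR(g)$ in $C^\infty([t_-,T]\times\overline\Omega)$ as $\e\to0$.

We now fix~$\e$ and take $W=u_\e+z$ and $F=g_1+Qz$. As $\p_r\rho^j=je^{-\gamma r}\rho^{j-1}$, we have $F^\flat\in\VV_j$. The profile $R=F-\FF^\sharp(W)$ does not depend on~$\lambda$, and it has zero mean by~\eqref{4.1}. Thus~\eqref{3.4} holds with $\delta=\lambda^{-20}$. By Proposition~\ref{p3.1}, for any~$k$ there is~$i$ such that
$$
\RR(F^\flat+\eta^i)\to u_\e\quad\mbox{in $C^k([t_-,T]\times\overline\Omega)$ as $\lambda\to\infty$}.
$$
Since $\eta^i\in\VV_0$, the proof is complete.
\end{proof}

\subsection{Approximate controllability by one scalar control}
\label{s4.2}
Let $\Psi\subset C_0^\infty(\omega)$ be a countable set which contains zero and is dense in~$L^6(\omega)$. The cubes of its elements are dense in~$L^2(\omega)$. We enumerate all finite lists $(\chi_1,\dots,\chi_n)$ of elements of~$\Psi$ in such a way that each list occurs infinitely often. Let~$B_m'$ be the block~\eqref{2.2} built from the $m^{\text{th}}$ list and an integer $\lambda_m'\ge n$. These integers are chosen successively, so large that
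\begin{equation}\label{4.2}
\|B_m'\|_\infty\le1/\lambda_m',\qquad\lambda_m'\ge\exp(\lambda_{m-1}'),\qquad
\|B_1'+\dots+B_{m-1}'\|_{C^m}\le\lambda_m'.
\end{equation}
We set $\phi_0=\sum_mB_m'$.

\begin{proposition}\label{p4.3}
The set $\{\RR(\zeta_0\phi_0):\zeta_0\in C_0^\infty(0,t_-)\}$ is dense in~$\Sol$.
\end{proposition}

\begin{proof}
Any element of~$\VV_\omega$ is a limit, in all the spaces $H^k([0,t_-],L^2)$, of finite sums
$$
g=\sum_jb_j(t)\psi_j(x)^3,\qquad b_j\in C_0^\infty(0,t_-),\quad\psi_j\in\Psi.
$$
By Proposition~\ref{p4.2}, it suffices to approximate~$\RR(g)$ for such a sum.

\smallskip
{\it Step~1. The profile}.
We use Case~I. Let $\tau_0\in C_0^\infty(0,t_-)$ be equal to~$1$ on the supports of all the~$b_j$. Given $\e>0$, take~$P_1$ and~$P_2$ from Lemma~\ref{l1.5} on~$\T^2$. Let~$H$ be an integer larger than three times every index~$k$ occurring in them, and set
$$
z=\sum_j\psi_j(x)\Bigl(\tau_0(t)P_1(H^j\Theta)-\frac{b_j(t)}{\alpha(t)}P_2(H^j\Theta)\Bigr).
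$$
A product of two or three terms of this sum has zero mean, unless they all have the same~$j$. Indeed, by the choice of~$H$, the frequencies would have to cancel for each~$j$ separately, and some~$j$ occurs only once. Hence $\alpha\langle z^3\rangle=-g$, and $\langle z^2\rangle\to0$ in~$C^\infty$ as $\e\to0$. Let~$u_\e$ be defined by~\eqref{4.1}. As before, it is enough to approximate~$u_\e$ on $[t_-,T]$ for a fixed~$\e$.

\smallskip
{\it Step~2. The control}.
We can write $z=\sum_{k\le n}a_k(t)\chi_k(x)c_k$ with $\chi_k\in\Psi$. Let~$m$ tend to infinity along the indices corresponding to the list $(\chi_1,\dots,\chi_n)$, and let $\lambda=\lambda_m'$. Set $B=B_m'$ and $\phi=B_1'+\dots+B_{m-1}'$, and define~$Z$ by~\eqref{2.2}. In view of~\eqref{4.2}, $\phi\in\CC(1)$. Take $W=u_\e+z$ and $F=Z^\sharp(\phi+B^\sharp)$. Then $R=F-\FF^\sharp(W)$ has zero mean by~\eqref{4.1}, and Lemma~\ref{l3.2} and~\eqref{3.3} give
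$$
G_1R=(G_1F-z)-G_1Ez-G_1\widetilde{N(W)}\in\CC(\lambda^{-15}).
$$
By Proposition~\ref{p3.1}, $\RR(Z(\phi+B))\to u_\e$ in $C^\infty([t_-,T]\times\overline\Omega)$. The same proposition shows that the solution with the force $Z(\phi+B)$ is uniformly bounded and that its $C^k$ norms grow polynomially in~$\lambda$.

It remains to restore the rest of the actuator. By~\eqref{4.2}, $\|\phi_0-\phi-B\|_\infty\le Ce^{-\lambda}$, while the $C^k$ norms of~$Z$ grow polynomially. Lemma~\ref{l1.2}\,(a) therefore implies that~$\RR(Z\phi_0)$ has the same limit.
\end{proof}

\subsection{Proof of Theorem~\ref{t4.1} and final remarks}
\label{s4.3}
Let~$\phi_0$ be as above, and let $\phi_1$, $\phi_2$, and~${\cal U}$ be given by Theorem~\ref{t2.1}. Since~${\cal U}$ is open and non-empty, Proposition~\ref{p4.3} provides $\zeta_0\in C_0^\infty(0,t_-)$ such that $u^-=\RR(\zeta_0\phi_0)\in{\cal U}$. Theorem~\ref{t2.1} then gives controls~$\zeta_1$ and~$\zeta_2$ that steer~$u^-$ to~$\hat u$ on $[t_-,T]$.\qed

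\begin{remark}\label{r4.4}
Neither the non-linearity nor the smoothness of the states can be dispensed with, however many actuators $\phi_i\in L^2$ are used.

Consider first the equation $\Box u=\sum_{i\le n}\zeta_i\phi_i$, and suppose that every smooth free solution can be brought to rest in time~$T$ by controls in~$L^2(0,T)$. By reversibility and the closed graph theorem, every such state is reached from zero at a cost bounded by its norm in a fixed Sobolev space. Compose the map $\zeta\mapsto\varPhi_u(T)$ with the spectral projection onto the frequencies not exceeding~$\mu$. By Weyl's law, the resulting operator has at least~$c\mu^3$ singular values greater than~$c\mu^{-k}$, for some~$k$. On the other hand, Taylor's formula for the propagator shows that it lies within~$Ce^{-\mu}$ of an operator of rank~$C\mu$. This is impossible for large~$\mu$.

Next, for the NLW, the map taking $\zeta\in L^2([0,T],\R^n)$ to the initial state of the solution with a given final state is compact with values in~$\HH$. Indeed, the response of the linear equation depends compactly on~$\zeta$, and the solution depends continuously on that response. Hence the states that can be steered to~$\hat u$ form a meagre subset of~$\HH$ (cf.~\cite{Tri}).
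\end{remark}

\begin{remark}
The only property of the lower blocks used in the proofs is that their sum belongs to $C_0^\infty(\omega)$ and has derivatives of the indicated size. We can therefore delete finitely many blocks from each actuator and add an arbitrary element of~$C_0^\infty(\omega)$. Thus the triples $(\phi_0,\phi_1,\phi_2)$ for which Theorem~\ref{t4.1} holds are dense in $L^2(\omega)^3$. We do not know whether one or two actuators would suffice, or whether they can be taken in~$H_0^1$.
\end{remark}

\end{document}
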